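\documentclass[12pt]{article}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,mathrsfs}
\usepackage{hyperref}
\usepackage{fullpage}

\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}

\DeclareMathOperator{\Tra}{Tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\lng}{length}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\rU}{\mathrm{U}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\Alt}{{\textstyle\bigwedge^2}}

\title{Jacquet-Rallis's fundamental lemma in corank two and triality}
\author{Claude}
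\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We formulate and prove a fundamental lemma for the action of $\rU_n$ on Hermitian matrices of size $n+2$, the infinitesimal form of a pair that is not spherical. It equates the orbital integrals of the unit element with $\GL_n$-orbital integrals on an intersection of quadrics. The same identity holds for $\Sp_{2n}$ acting on alternating matrices of size $2n+4$, where it reveals a triality symmetry. The proof is local and valid in every residual characteristic. The result contains Jacquet-Rallis's fundamental lemma, together with explicit transfers of arbitrary depth.
\end{abstract}

\tableofcontents

\section{The fundamental lemma in corank two: statement of the main result}

Let $F$ be a non-Archimedean local field of characteristic different from $2$; the residual characteristic is arbitrary. We write $\cO$ for its ring of integers, $\fp$ for the maximal ideal, $q$ for the order of the residue field and $\val$ for the normalized valuation. Let $(D,\cO_D,\kappa)$ be one of the triples
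$$(E,\ \cO_E,\ -1),\qquad (F\times F,\ \cO\times\cO,\ 1),\qquad (\Mat_2(F),\ \Mat_2(\cO),\ q),$$
where $E/F$ is the unramified quadratic extension. The algebra $D$ has a standard involution $\sigma$, with norm $N(\alpha)=\alpha^\sigma\alpha$ and trace $\Tra(\alpha)=\alpha+\alpha^\sigma$. For a matrix $M$ over $D$ we put $M^*={}^tM^\sigma$. Set
$$\fh_n=\{A\in \Mat_n(D)\mid A^*=A\},\qquad \rU_n=\{g\in \GL_n(D)\mid g^*g=1\}.$$
In the three cases $\rU_n$ is, respectively, a unitary group, $\GL_n$ and $\Sp_{2n}$. In the last one, $\fh_n$ is the space of alternating matrices of size $2n$.

The group $\rU_n$ acts on $\fh_{n+2}$ by conjugation through $g\mapsto \mathrm{diag}(g,1,1)$. The lower right $2\times 2$ block is invariant and we discard it. What remains is the space $\fX_n$ of pairs
$$X=(A,u),\qquad A\in\fh_n,\quad u=(u_1,u_2)\in \Mat_{n,2}(D),$$
with the action $g\cdot(A,u)=(gAg^{-1},gu)$.

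To describe the other side of the comparison, we regard $\fh_2$ as a quadratic space by means of
$$Q\begin{pmatrix} x_1& y^\sigma\\ y& x_2\end{pmatrix}=x_1x_2-N(y).$$
Let $\fY_n$ be the variety of quadruples $Y=(A,b,c,B)$, where $A\in\gl_n$, $b\in F^n$, $c:F^n\to\fh_2$ is a linear map and $B$ is an alternating form on $F^n$, such that
\begin{align}\label{eq quadric}
Q(c\xi)=B(A\xi,\xi)\quad\mbox{for all }\xi\in F^n.
\end{align}
We denote by $c_1$, $c_2$ and $c_D$ the coordinates $x_1$, $x_2$ and $y$ of $c$. The group $\GL_n$ acts on $\fY_n$ by transport of structure. The sets $\fX_n(\cO)$ and $\fY_n(\cO)$ consist of the elements all of whose entries are integral.

The {\em moments} of $X$ and $Y$ are the invariants
$$m_k(X)=u^*A^ku\in\fh_2,\qquad m_k(Y)=cA^kb\in \fh_2\qquad (k\geqslant 0).$$
For $i\in\{1,2\}$, let $\Delta_i$ be the determinant of the matrix $\big((m_{j+k})_{ii}\big)_{0\leqslant j,k<n}$. An element of $\fX_n(F)$ or $\fY_n(F)$ is called {\em regular} if $\Delta_1$ or $\Delta_2$ is nonzero, and two regular elements {\em match} if they have the same moments. When $Y$ is regular, $b$ is a cyclic vector for $A$ and we define the transfer factor
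$$\omega(Y)=\kappa^{\val\det(b,Ab,\ldots,A^{n-1}b)}.$$
The orbital integrals of the unit elements at regular $X$ and $Y$ are
$$O(X)=\int_{\rU_n(F)}\un_{\fX_n(\cO)}(g\cdot X)dg,\qquad O(Y)=\int_{\GL_n(F)}\un_{\fY_n(\cO)}(g\cdot Y)\omega(g\cdot Y)dg,$$
where $\rU_n(\cO)$ and $\GL_n(\cO)$ have volume one. Our main result is the following.

\begin{theo}\label{theo 1}
Let $Y\in\fY_n(F)$ be regular.
\begin{enumerate}
\item[(i)] If $Y$ matches $X\in\fX_n(F)$, then $O(X)=O(Y)$.
\item[(ii)] If $Y$ matches no element of $\fX_n(F)$, then $O(Y)=0$.
\end{enumerate}
\end{theo}

For $D=E$, take $u_1=0$ on one side and $c_1=0$, $c_D=0$, $B=0$ on the other. We recover the Lie algebra form of the fundamental lemma conjectured by Jacquet and Rallis \cite{JR}. Other specializations of $u_1$ give explicit transfers of arbitrary depth for their comparison. For $P\in E[z]$, define $\beta_{ij}\in F$ by
$$\sum_{i,j}\beta_{ij}s^it^j=\frac{(P(s)-P(t))(P^\sigma(s)-P^\sigma(t))}{s-t}.$$

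\begin{cor}\label{cor 1}
Let $f_P$ be the characteristic function of the set of $(A,u)\in\fh_n\times E^n$ such that $A$, $u$ and $P(A)u$ are integral. Let $f'_P$ be the characteristic function of the set of $(A,b,c)\in\gl_n(F)\times\Mat_{n,1}(F)\times \Mat_{1,n}(F)$ such that
$$A,\quad b,\quad c,\quad cP(A),\quad cP(A)P^\sigma(A)\quad\mbox{and}\quad \sum_{i,j}\beta_{ij}\,{}^t(cA^i)(cA^j)$$
are integral. Then $f'_P$ is a Jacquet-Rallis transfer of $f_P$: for the transfer factor $\omega$, their regular orbital integrals agree on matching orbits, and those of $f'_P$ vanish on the remaining orbits.
\end{cor}

When $D=\Mat_2(F)$, the quadratic space $\fh_2$ is that of alternating $4\times 4$ matrices with the Pfaffian. The visible symmetries of $\fX_n$ come from $\GL_2(D)=\GL_4(F)$, which acts on $\fh_2$ through the identity component of the similitude group. The variety $\fY_n$ is acted on by the whole orthogonal group.

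\begin{cor}[Triality]\label{cor 2}
Let $D=\Mat_2(F)$ and let $\tau$ be an isometry of the quadratic lattice $\fh_2(\cO)$, for instance the Hodge star. If $X,X'\in\fX_n(F)$ are regular and $m_k(X')=\tau m_k(X)$ for every $k$, then $O(X)=O(X')$.
\end{cor}

The reason for the name is that $\mathrm{SO}_8$ acts on these orbital integrals through the Weil representation, with $\GL_4$ as a Siegel Levi subgroup. The Hodge star corresponds to a symmetry of the diagram $D_4$ that exchanges the standard representation with a half-spin representation.

Jacquet-Rallis's fundamental lemma was proved by Yun \cite{Yu} in large positive characteristic, and Gordon's appendix to that paper carries it over to $p$-adic fields with $p$ large. Beuzart-Plessis \cite{BP} found a local proof for all $p$, which rests on Zhang's theorem \cite{Zha} that the transfer commutes with a partial Fourier transform. Leslie \cite{Le} extended the lemma to spherical Hecke algebras, and Mao and Wan \cite{MW} recently adapted the method of \cite{BP} to orthogonal groups in corank one. Comparisons in higher corank were proposed by Liu \cite{Liu}, with a unipotent subgroup added to $\rU_n$ in order to retain multiplicity one. All these results concern spherical pairs. The variety $(\rU_n\times\rU_{n+2})/\rU_n$ is not spherical, and to our knowledge no fundamental lemma had been formulated for it. The obvious candidate $\gl_{n+2}$ for the other side is not suitable when $D=E$, because its moments lie in $\gl_2$ rather than in $\fh_2$.

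Equation \eqref{eq quadric} was suggested by the description of instantons in \cite{ADHM}, combined with the exceptional isomorphisms between classical groups, but neither is used below. The plan of the proof is borrowed from \cite{BP}: an induction settles the case where one moment is a unit, and invariance under $\SL_2$ gives the rest. The new ingredient is Proposition \ref{prop theta}, which expresses $O(Y)$ as a sum of theta functions indexed by symplectic lattices. It makes the invariance under $\SL_2(\cO)$ evident, so that Zhang's theorem is not needed. In this form Theorem \ref{theo 1} is an analogue, over an arbitrary monogenic order, of Eichler's commutation relation between Hecke operators and theta series \cite{Ei}.

The results of this note are local and fall short of a comparison of trace formulas. We prove neither the existence of smooth transfer in corank two nor a formula for periods, and we have no statement in corank three or more.

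\section{Regular orbits and lattices}\label{Section orbits}

It is convenient to free both sides from the choice of a basis. By a Hermitian space we mean a free right $D$-module $V$ with a nondegenerate Hermitian form $h$, linear in the second variable. From now on, $X$ denotes a Hermitian space of rank $n$ together with a self-adjoint endomorphism $A$ and two vectors $u_1,u_2$. Its moments are $m_k=(h(u_i,A^ku_j))_{i,j}$, and we set
\begin{align}\label{eq OX}
O(X)=\#\{L\subset V \mbox{ self-dual $\cO_D$-lattice}\mid AL\subset L,\ u_1,u_2\in L\}.
\end{align}
Similarly, we allow $Y$ to be defined on any $F$-vector space of dimension $n$, and set
\begin{align}\label{eq OY}
O(Y)=\sum_{\Lambda}\kappa^{\lng(\Lambda/\cO[A]b)}.
\end{align}
Here $\Lambda$ runs over the lattices {\em on which $Y$ is integral}, that is, those satisfying $A\Lambda\subset\Lambda$, $b\in\Lambda$, $c\Lambda\subset\fh_2(\cO)$ and $B(\Lambda,\Lambda)\subset\cO$.

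Every self-dual lattice $L$ has an orthonormal basis. Indeed, $L$ is also self-dual for $\Tra\circ h$, so if $L\neq0$ it contains a vector $v$ with $h(v,v)\in\cO^\times$. As $N(\cO_D^\times)=\cO^\times$, we may take $h(v,v)=1$, split off $v\cO_D$ and continue. Consequently \eqref{eq OX} and \eqref{eq OY} agree with the previous definitions, and $O(X)=0$ if $V$ is not the standard Hermitian space. We shall see in Lemma \ref{lem orbits} that every regular $Y$ matches some $X$ in this wider sense. Hence both parts of Theorem \ref{theo 1} follow from the statement
\begin{align}\label{eq goal}
O(X)=O(Y)\quad\mbox{for all matching regular $X$ and $Y$ of rank $n$.}
\end{align}

Let $a\in F[z]$ be monic of degree $n$ and put $K=F[z]/(a)$ and $K_D=K\otimes_FD$. Let $\ell:K\to F$ be a linear form such that the pairing $(\xi,\xi')\mapsto\ell(\xi\xi')$ is nondegenerate. We extend $\ell$ to a map $K_D\to D$, and $\sigma$ and $N$ to $K_D$. For a lattice $M\subset K$, we write $M^\vee$ for its dual and $M_D=M\otimes_{\cO}\cO_D$. When $a\in\cO[z]$ we put $R=\cO[z]/(a)$.

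The pairing identifies $K$ with its dual. It therefore identifies $\Alt K$ with the alternating forms on $K$, and $\Sym^2K$ with the quadratic forms on $K$ (both squares are taken over $F$). We denote the product of $\Sym^2 K$ by $\odot$. If $B\in\Alt K$, then the quadratic form $\xi\mapsto B(z\xi,\xi)$ is $\partial B$, where
$$\partial(\zeta\wedge\zeta')=z\zeta\odot\zeta'-\zeta\odot z\zeta'.$$
Define
$$\varphi:K\oplus\Alt K\to\Sym^2K,\qquad \varphi(x,B)=1\odot x-\partial B.$$

\begin{lem}\label{lem index}
The map $\varphi$ is an isomorphism. If $a\in\cO[z]$ and $M\supset R$ is a $z$-stable lattice, then $\varphi(M\oplus\Alt M)$ is a sublattice of $\Sym^2M$ of index $[M:R]$.
\end{lem}

\noindent\underline{Proof}: We have $z^i\odot z^j-z^{i-1}\odot z^{j+1}=\partial(z^{i-1}\wedge z^j)$ for $i\geqslant1$. Thus $z^i\odot z^j$ is congruent to $1\odot z^{i+j}$ modulo the image of $\partial$. So $\varphi$ is onto, and it is bijective by a dimension count. If $a\in\cO[z]$, the same argument gives $\varphi(R\oplus\Alt R)=\Sym^2R$. The last assertion follows from
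$$[\Sym^2M:\Sym^2R]=[M:R]^{n+1},\qquad [M\oplus\Alt M:R\oplus\Alt R]=[M:R]^{n}.\quad\blacksquare$$

For $y\in K_D$, let $\nu(y)\in\Sym^2K$ be the quadratic form $\xi\mapsto N(\ell(\xi y))$. Explicitly, if $y=\sum_i\zeta_i\alpha_i$ with $\zeta_i\in K$ and $\alpha_i\in D$, then
\begin{align}\label{eq nu}
\nu(y)=\sum_iN(\alpha_i)\,\zeta_i\odot\zeta_i+\sum_{i<j}\Tra(\alpha_i^\sigma\alpha_j)\,\zeta_i\odot\zeta_j.
\end{align}
The multiplication map $\Sym^2K\to K$ kills the image of $\partial$ and sends $\nu(y)$ to $N(y)$. By Lemma \ref{lem index}, we therefore have
\begin{align}\label{eq By}
\varphi^{-1}(\nu(y))=(N(y),B_y)
\end{align}
for a unique $B_y\in\Alt K$. We attach two objects to the triple $(a,\ell,y)$:
\begin{itemize}
\item $X(a,\ell,y)$ is the space $K_D$ with the form $h(v,v')=\ell(v^\sigma v')$, the endomorphism $z$ and the vectors $u_1=y$, $u_2=1$;
\item $Y(a,\ell,y)$ is the space $K$ with $A=z$, $b=1$, $B=B_y$ and
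$$c\xi=\begin{pmatrix}\ell(\xi N(y))&\ell(\xi y^\sigma)\\ \ell(\xi y)&\ell(\xi)\end{pmatrix}.$$
\end{itemize}
Equation \eqref{eq quadric} holds by \eqref{eq By}. The two objects have the same moments, and $\Delta_2\neq0$.

\begin{lem}\label{lem orbits}
Every $X$, resp.\ $Y$, with $\Delta_2\neq0$ is isomorphic to some $X(a,\ell,y)$, resp.\ $Y(a,\ell,y)$. The triple $(a,\ell,y)$ is determined, by the same rule on both sides, by the entries $(m_k)_{22}$ and $(m_k)_{21}$ of the moments.
\end{lem}

\noindent\underline{Proof}: Consider $X$ first. The Gram matrix of $u_2,Au_2,\ldots,A^{n-1}u_2$ belongs to $\GL_n(F)$, so these vectors form a basis of $V$. Their products with $A^nu_2$ lie in $F$, hence so do the coordinates of $A^nu_2$. This provides $a\in F[z]$ and an isomorphism $V\simeq K_D$ taking $A$ to $z$ and $u_2$ to $1$. It takes $h$ to the form defined by $\ell(z^k)=(m_k)_{22}$, and $u_1$ to the unique $y$ such that $\ell(z^ky)=(m_k)_{21}$ for all $k$.

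For $Y$, the cyclic vector $b$ identifies the underlying space with $K$, where $a$ is the characteristic polynomial of $A$. The form $\ell=c_2$ is nondegenerate, so $c_1=\ell(x\,\cdot)$ and $c_D=\ell(y\,\cdot)$ for unique $x\in K$ and $y\in K_D$. Equation \eqref{eq quadric} reads $\varphi(x,B)=\nu(y)$, whence $x=N(y)$ and $B=B_y$.

On both sides, the coefficients of $a=z^n+\sum_{j<n}a_jz^j$ are the unique solution of the system $(m_{n+k})_{22}+\sum_{j<n}a_j(m_{j+k})_{22}=0$ for $0\leqslant k<n$. $\blacksquare$

\medskip

We shall use two operations on $X$: exchanging $u_1$ and $u_2$, and replacing $u_1$ by $u_1-u_2\alpha$ with $\alpha\in\cO_D$. They transform the moments by
\begin{align}\label{eq moves}
\begin{split}
(x_1,x_2,y)&\mapsto(x_2,x_1,y^\sigma),\\
(x_1,x_2,y)&\mapsto(x_1-\Tra(\alpha^\sigma y)+N(\alpha)x_2,\ x_2,\ y-x_2\alpha).
\end{split}
\end{align}
These are isometries of the lattice $\fh_2(\cO)$, so they also act on $Y$, by composition with $c$. They preserve $O(X)$, $O(Y)$ and the matching. In particular, the first one reduces the case $\Delta_1\neq0$ to the case $\Delta_2\neq 0$.

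\section{Induction and the case of a unit moment}

We argue by induction on $n$. For $n=0$ both sides of \eqref{eq goal} are equal to $1$. In what follows $n\geqslant1$, and \eqref{eq goal} is assumed in rank $n-1$.

\begin{lem}\label{lem unit}
Let $X$ and $Y$ be matching elements of rank $n$. Suppose that, for some $i\in\{1,2\}$, we have $\Delta_i\neq0$ and $\lvert (m_0)_{ii}\rvert\geqslant1$. Then $O(X)=O(Y)$.
\end{lem}

\noindent\underline{Proof}: Both sides vanish unless $m_0\in\fh_2(\cO)$, which we now assume. Using \eqref{eq moves}, we may suppose that $i=2$, that $\mu=(m_0)_{22}$ is a unit and that $(m_0)_{21}=0$. Put $d=\mu^{-1}(m_1)_{22}$.

Let $V'$ be the orthogonal complement of $u_2$ in $V$. Put $u'_1=u_1$ and $u_2'=Au_2-du_2$, which are vectors of $V'$. There is a self-adjoint endomorphism $A'$ of $V'$ such that
$$Av=A'v+u_2\,\mu^{-1}h(u_2',v)\qquad(v\in V').$$
This defines an element $X'$ of rank $n-1$. The bases $(u_2,Au_2,\ldots,A^{n-1}u_2)$ and $(u_2,u_2',\ldots,A'^{\,n-2}u'_2)$ differ by a unipotent triangular matrix over $F$, so $\Delta_2(X')=\mu^{-1}\Delta_2(X)\neq0$. The self-dual lattices containing $u_2$ are the lattices $u_2\cO_D\oplus L'$ with $L'$ self-dual in $V'$. Such a lattice contributes to $O(X)$ exactly when $d\in\cO$ and $L'$ contributes to $O(X')$. Hence
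\begin{align}\label{eq redX}
O(X)=\un_{\cO}(d)\,O(X').
\end{align}

We turn to $Y$. Since $c_2b=\mu$, its underlying space is $Fb\oplus\ker c_2$. Put $b'=Ab-db\in\ker c_2$, and for $\xi\in\ker c_2$ put
$$c_1'\xi=\mu^{-1}B(\xi,b),\qquad c_2'\xi=c_2A\xi,\qquad c_D'\xi=c_D\xi,\qquad A'\xi=A\xi-\mu^{-1}(c'_2\xi)\,b.$$
Let $B'$ be the restriction of $B$ to $\ker c_2$. As $c_Db=0$, we have
$$Q(c(tb+\xi))=t\mu\,(t\,c_1b+c_1\xi)-N(c_D\xi).$$
Comparing the coefficients of $1$, $t$ and $t^2$ in \eqref{eq quadric} at the vector $tb+\xi$, we find
\begin{align}
(c_1'\xi)(c_2'\xi)-N(c'_D\xi)&=B'(A'\xi,\xi),\label{eq t0}\\
c_1\xi&=c_1'A'\xi-d\,c_1'\xi+\mu^{-1}B'(b',\xi),\label{eq t1}\\
c_1b&=c_1'b'.\label{eq t2}
\end{align}
By \eqref{eq t0}, $Y'=(A',b',c',B')$ satisfies \eqref{eq quadric} in rank $n-1$. The lattices that contain $b$ and on which $c_2$ is integral are the lattices $\Lambda=\cO b\oplus\Lambda'$ with $\Lambda'\subset\ker c_2$. If $Y$ is integral on $\Lambda$, then clearly $d\in\cO$ and $Y'$ is integral on $\Lambda'$. The converse also holds: the only condition that is not immediate is the integrality of $c_1$, and it results from \eqref{eq t1} and \eqref{eq t2}. In this situation $\cO[A]b=\cO b\oplus\cO[A']b'$. Therefore
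\begin{align}\label{eq redY}
O(Y)=\un_{\cO}(d)\,O(Y').
\end{align}

It remains to check that $X'$ and $Y'$ match. Write $m(z)=\sum_{k\geqslant 0}m_kz^{-k-1}$, and let $m'(z)$ be the analogous series for $Y'$. From the definitions,
$$(z-A)\big(b+(z-A')^{-1}b'\big)=\big(z-d-\mu^{-1}m'(z)_{22}\big)\,b.$$
Applying $c_2(z-A)^{-1}$ and $c_D(z-A)^{-1}$, we obtain
$$m(z)_{22}=\frac{\mu}{z-d-\mu^{-1}m'(z)_{22}},\qquad m(z)_{21}=\frac{m'(z)_{21}}{z-d-\mu^{-1}m'(z)_{22}}.$$
The same computation applies to $X$, with $(u_2,u_2')$ in place of $(b,b')$ and with $h(\cdot,u_2)$, $h(\cdot,u_1)$ in place of $c_2$, $c_D$. It gives the same two formulas for the moments of $X'$. Thus the moments of $X'$ and $Y'$ have the same entries in positions $(2,2)$ and $(2,1)$. In particular $\Delta_2(Y')\neq0$, and Lemma \ref{lem orbits} shows that $X'$ and $Y'$ match. We conclude by \eqref{eq redX}, \eqref{eq redY} and the induction hypothesis. $\blacksquare$

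\section{Weil representations and symplectic lattices}\label{Section Weil}

Fix $(a,\ell)$ as in Section \ref{Section orbits}, and consider the functions of $y\in K_D$ given by
$$\Phi_{\fX}(y)=O(X(a,\ell,y)),\qquad \Phi_{\fY}(y)=O(Y(a,\ell,y)).$$
Both vanish identically unless $a\in\cO[z]$ and $R\subset R^\vee$, and we assume these two conditions in this section. Put $e=\lng(R^\vee/R)$. By \eqref{eq OX},
\begin{align}\label{eq PhiX}
\Phi_{\fX}=\sum_L\un_L,
\end{align}
where $L$ runs over the finite set of self-dual $z$-stable $\cO_D$-lattices containing $R_D$. In \eqref{eq OY} we substitute $M=\Lambda^\vee$, so that $\lng(\Lambda/R)=e-\lng(M/R)$. The forms $c_2$, $c_D$, $c_1$ and $B_y$ are integral on $\Lambda$ if and only if, respectively, $1\in M$, $y\in M_D$, $N(y)\in M$ and $B_y\in\Alt M$. In view of \eqref{eq By}, this gives
\begin{align}\label{eq PhiY}
\Phi_{\fY}(y)=\kappa^e\sum_{M}\kappa^{-\lng(M/R)}\,\un_{M_D}(y)\,\un_{\varphi(M\oplus\bigwedge^2 M)}(\nu(y)),
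\end{align}
where $M$ runs over the $z$-stable lattices with $R\subset M\subset R^\vee$.

We equip $W=K\oplus K$ with the symplectic form over $F$
$$\langle(\zeta,\xi),(\zeta',\xi')\rangle=\ell(\zeta\xi'-\xi\zeta').$$
For $g\in\GL_F(K)$, with adjoint $g^\dagger$, put $\mathsf{m}(g)(\zeta,\xi)=(g\zeta,(g^\dagger)^{-1}\xi)$. For a symmetric bilinear form $s$ on $K$, written $s(\zeta,\zeta')=\ell(\zeta\cdot S\zeta')$, put $\mathsf{n}(s)(\zeta,\xi)=(\zeta,\xi+S\zeta)$. These elements generate a Siegel parabolic subgroup of $\Sp(W)$. We view $s$ as the linear form on $\Sym^2K$ that takes $\zeta\odot\zeta'$ to $s(\zeta,\zeta')$.

Let $\psi$ be a character of $F$ of conductor $\cO$. The quadratic space $(D,N)$ has even dimension. The Weil representation attached to it is therefore a genuine linear representation $\rho$ of $\Sp(W)$, with no need for a covering, on $C_c^\infty(K_D)$. We use it only through the standard formulas of the Schr\"odinger model (see \cite{We} and \cite{Ku}):
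\begin{align}
\rho(\mathsf{m}(g))f(y)&=\eta(\det g)\lvert\det g\rvert^{-\dim (D)/2}f(g^{-1}y),\label{eq m}\\
\rho(\mathsf{n}(s))f(y)&=\psi\big(s(\nu(y))\big)f(y),\label{eq n}
\end{align}
and an element that exchanges the two summands of $W$ acts by a nonzero multiple of the corresponding Fourier transform. Here $\eta$ is the discriminant character of $(D,N)$. It is $(-1)^{\val}$ if $D=E$ and is trivial otherwise.

The subgroup $\SL_2(F)\subset\Sp(W)$, acting on the second factor of $W=K\otimes F^2$, commutes with $z$. It contains the unipotent elements $\mathsf{n}_t:(\zeta,\xi)\mapsto(\zeta,\xi+t\zeta)$, and by \eqref{eq n} we have
\begin{align}\label{eq nt}
\rho(\mathsf{n}_t)f(y)=\psi\big(t\,\ell(N(y))\big)f(y).
\end{align}

Let $\cL_0=R\oplus R^\vee$, a self-dual lattice of $W$. By \eqref{eq nu}, \eqref{eq m} and \eqref{eq n}, the function $\un_{R_D}$ is fixed by $\mathsf{m}(g)$ when $gR=R$, and by $\mathsf{n}(s)$ when $s$ is integral on $R$. Because $\cO_D$ is self-dual for the trace form, it is also an eigenvector of the Weyl element attached to a basis of $R$. Hence it is fixed by the integral points of the opposite unipotent radical as well. These elements generate the stabilizer of $\cL_0$. As $\Sp(W)$ is transitive on the self-dual lattices of $W$, we can define for each of them
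$$\theta_{\cL}=\rho(g)\un_{R_D},\qquad\mbox{where }\cL=g\cL_0.$$
By construction, $\rho(g)\theta_{\cL}=\theta_{g\cL}$ for every $g\in\Sp(W)$.

\begin{prop}\label{prop theta}
We have
$$\Phi_{\fY}=\kappa^e\sum_{\cL}\theta_{\cL},$$
where $\cL$ runs over the finite set of self-dual $z$-stable lattices of $W$ that contain $R\oplus R$.
\end{prop}

\noindent\underline{Proof}: By the Iwasawa decomposition, the self-dual lattices of $W$ are the lattices
$$\cL=\mathsf{n}(s)(M\oplus M^\vee)=\{(\zeta,\xi)\mid \zeta\in M,\ \xi-S\zeta\in M^\vee\}.$$
The lattice $M$ is determined by $\cL$, and $s$ is determined modulo the linear forms that are integral on $\Sym^2M$. We read off the following equivalences.
\begin{itemize}
\item $\cL$ contains $(0,1)$ if and only if $1\in M^\vee$.
\item $\cL$ contains $(1,0)$ if and only if $1\in M$ and $s(1\odot M)\subset\cO$.
\item $\cL$ is $z$-stable if and only if $M$ is $z$-stable and $(Sz-zS)M\subset M^\vee$. The last inclusion means that $s(\partial\Alt M)\subset\cO$.
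\end{itemize}
So the sum of the proposition runs over the lattices $M$ of \eqref{eq PhiY} and, for each $M$, over the classes of forms $s$ that are integral on $\varphi(M\oplus\Alt M)$. The map $s\mapsto\psi\circ s$ identifies these classes with the characters of the finite group
$$T_M=\Sym^2M/\varphi(M\oplus\Alt M).$$

Let $r=\lng(M/R)$. If $M=gR$, then $\val\det g=-r$, and in each of the three cases the scalar in \eqref{eq m} is $(\kappa q)^{-r}$. Hence
$$\theta_{\cL}(y)=(\kappa q)^{-r}\,\psi\big(s(\nu(y))\big)\,\un_{M_D}(y).$$
For $y\in M_D$ we have $\nu(y)\in\Sym^2M$ by \eqref{eq nu}. The sum of $\psi(s(\nu(y)))$ over $s$ is then zero unless $\nu(y)\in\varphi(M\oplus\Alt M)$. In that case it equals the order of $T_M$, which is $q^r$ by Lemma \ref{lem index}. The total contribution of $M$ is thus exactly the term indexed by $M$ in \eqref{eq PhiY}. $\blacksquare$

\begin{prop}\label{prop invariance}
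The functions $\Phi_{\fX}$ and $\Phi_{\fY}$ belong to $C_c^\infty(K_D)$ and are fixed by $\SL_2(\cO)$.
\end{prop}

\noindent\underline{Proof}: The group $\SL_2(\cO)$ preserves $R\oplus R$ and commutes with $z$. It therefore permutes the lattices of Proposition \ref{prop theta}, which proves the assertion for $\Phi_{\fY}$.

Let $L$ be one of the lattices of \eqref{eq PhiX}. Since $\ell(N(y))=h(y,y)$ is integral on $L$, the function $\un_L$ is fixed by $\mathsf{n}_t$ for $t\in\cO$. The Weyl element of $\SL_2(F)$ acts by a multiple of the Fourier transform for the form $\Tra\circ h$, for which $L$ is self-dual. So $\un_L$ is an eigenvector of the Weyl element, and is fixed by the integral points of the opposite unipotent subgroup too. The two unipotent subgroups generate $\SL_2(\cO)$. $\blacksquare$

\section{Conclusion of the proofs}

By Lemma \ref{lem orbits} and \eqref{eq moves}, statement \eqref{eq goal} in rank $n$ amounts to the vanishing of $\Phi=\Phi_{\fX}-\Phi_{\fY}$ for every pair $(a,\ell)$. We may assume that $a\in\cO[z]$ and $R\subset R^\vee$. By Proposition \ref{prop invariance}, $\Phi$ is locally constant and fixed by $\SL_2(\cO)$.

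The moments attached to $(a,\ell,y)$ satisfy $(m_k)_{11}=\ell(z^kN(y))$. Thus $\Delta_1\neq0$ as soon as $N(y)$ is invertible in $K$, which holds for $y$ in a dense subset of $K_D$. Lemma \ref{lem unit} with $i=1$ then shows that $\Phi$ vanishes on a dense subset of the open set $\{\lvert\ell(N(y))\rvert\geqslant1\}$, hence on all of it. In other words, $\ell(N(y))\in\fp$ on the support of $\Phi$. By \eqref{eq nt}, $\Phi$ is fixed by $\mathsf{n}_t$ for every $t\in\fp^{-1}$.

We now finish as in \cite{BP}. These elements and $\SL_2(\cO)$ generate $\SL_2(F)$, so $\Phi$ is fixed by $\mathsf{n}_t$ for all $t\in F$. By \eqref{eq nt} again, its support lies in the cone $\ell(N(y))=0$. This cone has empty interior, since $\ell\circ N$ is a nondegenerate quadratic form on $K_D\neq0$. Therefore $\Phi=0$, and Theorem \ref{theo 1} is proved.

\medskip

\noindent\underline{Proof of Corollary \ref{cor 1}}: To $(A,u)$ we attach $X=(A,(P(A)u,u))$. To $(A,b,c)$ we attach the quadruple $Y$ with the same $A$ and $b$, and with
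$$c_1=cP(A)P^\sigma(A),\qquad c_2=c,\qquad c_D=cP(A),\qquad B(\xi,\xi')=\sum_{i,j}\beta_{ij}(cA^i\xi)(cA^j\xi').$$
The polynomial $\beta=\sum\beta_{ij}s^it^j$ is antisymmetric, so $B$ is alternating. For the same reason, $2B(A\xi,\xi)$ is the image of
$$(s-t)\beta=PP^\sigma(s)+PP^\sigma(t)-P(s)P^\sigma(t)-P^\sigma(s)P(t)$$
under the linear map $s^it^j\mapsto(cA^i\xi)(cA^j\xi)$. This image is $2(c_1\xi)(c_2\xi)-2N(c_D\xi)$, so $Y\in\fY_n(F)$. The two constructions are equivariant, and they pull $\un_{\fX_n(\cO)}$ and $\un_{\fY_n(\cO)}$ back to $f_P$ and $f'_P$. Regularity in the sense of Jacquet and Rallis is the condition $\Delta_2\neq0$. Their matching condition, $u^*A^ku=cA^kb$ for all $k$, is equivalent to the matching of $X$ and $Y$. Finally, if $Y$ matches any element of $\fX_n(F)$, then $(A,b,c)$ matches the pair obtained from that element by forgetting $u_1$. The corollary now follows from the two parts of Theorem \ref{theo 1}. $\blacksquare$

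\medskip

\noindent\underline{Proof of Corollary \ref{cor 2}}: By Lemma \ref{lem orbits} and \eqref{eq moves}, $X$ matches some $Y=(A,b,c,B)$. The quadruple $Y'=(A,b,\tau\circ c,B)$ belongs to $\fY_n(F)$ and has the moments of $X'$, so it is regular and matches $X'$. It is integral on the same lattices as $Y$. Hence $O(X)=O(Y)=O(Y')=O(X')$. $\blacksquare$

\end{document}
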